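\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{informal}{Theorem}

\newcommand{\QMA}{\mathsf{QMA}}
\newcommand{\QCMA}{\mathsf{QCMA}}
\newcommand{\QCIP}{\mathsf{QCIP}}
\newcommand{\QMAH}{\mathsf{QMAH}}
\newcommand{\TOW}{\mathsf{TOWER}}
\newcommand{\BQP}{\mathsf{BQP}}
\newcommand{\PiP}{\Pi^{\mathsf P}}
\newcommand{\SigP}{\Sigma^{\mathsf P}}
\newcommand{\YES}{\mathsf{YES}}
\newcommand{\NO}{\mathsf{NO}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\E}{\mathbb E}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\Ber}{\mathrm{Bernoulli}}

\title{The $\QMA$ Hierarchy Is Infinite\\ Relative to a Random Oracle\\[0.5em]
{\large\itshape or, Quantum Proofs Do Not Save a Quantifier}}
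\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Relative to a random oracle, the polynomial hierarchy is infinite (H\aa stad, Rossman, Servedio, and Tan, 2017), and so are its analogues with quantum verifiers and classical proofs (Agarwal and Ben-David, 2024). Less is known about the hierarchy $\QMA\subseteq\QMA^{\QMA}\subseteq\cdots$ built from quantum proofs. Aaronson, Ingram, and Kretschmer (2022) separated it from $\mathsf{PP}$, but their work leaves open whether it is infinite.

We show that it is. With probability one over a random oracle $R$, for every $k\ge1$,
\[
  (\PiP_k)^R\not\subseteq\QMAH_k^R,
\]
where $\QMAH_k$ is the $k$-th level of the hierarchy. This is tight, because $\SigP_k\subseteq\QMAH_k$ and $\PiP_k\subseteq\QMAH_{k+1}$. The separation holds even if every level is given an interactive proof with entangled provers.

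The main tool replaces a quantum verifier and its provers by a narrow DNF. It adapts the incompressibility method that Cakan (2026) used against classical messages, and it places no bound on the length or the nature of the proof. It also gives a switching lemma for $\QMA$ in which an inverse-polylogarithmic fraction of the variables survives.
\end{abstract}

\noindent\textbf{Keywords:} Quantum complexity, quantum witnesses, polynomial hierarchy, random oracles, switching lemmas.

\tableofcontents

\section{Introduction}

A basic belief of complexity theory is that each additional quantifier adds power. The standard evidence is relativized. H\aa stad~\cite{Has86}, following Yao, gave an oracle that makes the polynomial hierarchy infinite, and H\aa stad, Rossman, Servedio, and Tan~\cite{HRST17} proved that a random oracle does so too. The same question can be asked of the tower
\[
  \QMAH_1=\QMA,\qquad \QMAH_{k+1}=\QMA^{\QMAH_k},
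\]
in which each level receives a quantum proof and queries the level below in superposition.

\paragraph{Quantum hierarchies under a random oracle.}
Aaronson, Ingram, and Kretschmer~\cite{AIK22} proved that a random oracle separates $\mathsf{PP}$ from this tower, and $\SigP_{k+1}$ from $\BQP^{\SigP_k}$. Agarwal and Ben-David~\cite{ABD24} proved that the two hierarchies with quantum verifiers and \emph{classical} proofs, $\mathsf{QCPH}$ and $\mathsf{QCMAH}$, are infinite relative to a random oracle. More recently, Turturean~\cite{Tur26} proved the Aaronson--Ambainis conjecture. Cakan, Khurana, and Tomer~\cite{CKT26} used a strengthening of it to dequantize verifiers of classical witnesses in the random oracle model.

These results do not separate the levels of $\QMAH$. With a classical proof, one can simplify the verifier once for each witness and take a union bound. There are too many quantum witnesses for this.

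\paragraph{Can quantum proofs replace a quantifier?}
The difference between the two kinds of proof is real. Cakan~\cite{Cak26a} constructed a classical oracle relative to which no classical interaction with a quantum verifier can replace a quantum proof. Wang~\cite{Wan26} and Cakan~\cite{Cak26b} constructed classical oracles relative to which $\QMA$ lies outside all of $\mathsf{QCMAH}$. So results on classical proofs cannot be transferred by a relativizing simulation, and the following question remains.

\begin{quote}
\centering\itshape
Can a fixed number of layers of quantum proofs do the work of arbitrarily many classical quantifiers?
\end{quote}

\subsection{Our Results}

Relative to a random oracle they cannot. In fact, they do not save even one quantifier.

\begin{informal}[Informal; see Theorem~\ref{thm:random}]
With probability one over a random oracle $R$, for every $k\ge1$,
\[
  (\PiP_k)^R\not\subseteq\QMAH_k^R .
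\]
The same holds if any of the $k$ levels uses $\QMA(2)$, $\QCIP$, $\mathsf{QIP}$, $\mathsf{MIP}^*$, or another standard proof system in place of $\QMA$.
\end{informal}

Hence, relative to a random oracle, $\QMAH$ is infinite, no level is closed under complement, and $\SigP_{k+1}\not\subseteq\BQP^{\QMAH_k}$. The level-by-level oracle separations of~\cite{HRST17,AIK22,ABD24} mentioned above are special cases. Our result concerns towers of oracle calls. It does not cover the class $\mathsf{QPH}$, in which a single verifier receives alternately quantified quantum states.

\paragraph{Technical contribution.}
The lower bound of~\cite{Cak26a}, which builds on work of Cakan, Goyal, and Shmueli, rests on \emph{incompressibility}: any fixed set of $t$ oracle entries is marked with probability exponentially small in $t$. That paper uses it in two ways. It makes a quantum verifier effectively classical, against all provers at once. It also lets a cheating prover fix a \emph{largest eligible set} of entries, after which no other entry is likely to be marked.

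We combine these two steps into a simulation theorem that also applies to quantum proofs (Theorem~\ref{thm:sim}). This needs an additional hypothesis, since the separation of~\cite{Cak26a} shows that incompressibility alone is not enough. Our hypothesis is that the oracle does not reveal \emph{which} of its marks are the incompressible ones. One consequence is a switching lemma.

\begin{informal}[Informal; see Theorem~\ref{thm:uniform}]
Consider a $Q$-query quantum verifier on $m$ input bits, with arbitrary provers. After a random restriction that keeps each bit with probability $1/\poly(Q,t,\log m)$, a decision tree of depth $t$ gives a valid answer, except with probability $4\cdot2^{-t}$.
\end{informal}

In the quantum restriction lemmas of~\cite{AIK22,ABD24}, the survival probability is polynomially small in $m$. The authors of~\cite{AIK22} asked whether an inverse-polylogarithmic probability suffices for $\QMA$.

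\subsection{Organization}

Section~\ref{sec:overview} outlines the argument and Section~\ref{sec:prelims} fixes the model. Sections~\ref{sec:sim} and~\ref{sec:switch} develop the tools. Section~\ref{sec:dist} defines the hard problem and states an average-case separation, whose two halves are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}. Appendix~\ref{app:oracle} derives the random oracle theorem.

\section{Technical Overview}
\label{sec:overview}

\subsection{Model and Our Main Theorem}

On a fixed input, a tower of $k$ verifiers is a circuit of depth $k$ over the oracle bits. Each gate is a promise problem that asks whether some prover convinces a given verifier.

We use only one property of these gates. Every YES input $x$ carries a weight vector $a_x$, namely the query magnitudes of an accepting run. Every NO input differs from $x$ on a set of weight more than $1/W$, where $W$ is polynomial in the number of queries. We call such a gate \emph{$W$-certified}. Our main theorem says that depth-$k$ circuits of certified gates cannot decide a certain $\PiP_k$ predicate on noticeably more than half of all oracles.

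\subsection{Oracle Intuition}

The predicate is a tree of NOR gates, a variant of the Sipser function. Call a node \emph{marked} if its value is one. We choose the fan-ins so that each node below the root is marked with probability about $2^{-n}$. A typical node then has about $n\ln2$ marked children, hidden among exponentially many.

For $k=1$, the verifier must certify that the root has no marked child. This fails by the argument of Fortnow and Sipser~\cite{FS88}: a few random marks almost surely carry little weight under the certificate. For larger $k$ we use random projections~\cite{HRST17}. Each projection removes one level of the tree and should remove one layer of the circuit. A switching lemma achieves this for narrow DNFs, so it remains to turn a certified gate into one.

\subsection{Classical Simulation}

A certificate may spread its weight over exponentially many coordinates. For instance, the prover can send the uniform superposition over all marks. Two independent oracles share almost no marks, so such a certificate is useless for any other oracle.

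We therefore reveal a \emph{reference}: most of the input, including most of its marks. Let $Z$ be the set on which the input differs from the reference. We arrange two properties.
\begin{itemize}
\item Given the reference, $Z$ is incompressible.
\item Given the input, $Z$ is a sparse random set.
\end{itemize}
By the second property, the certificate of $x$ has little weight on its own set $Z$, apart from a few heavy coordinates. By the first, any class of YES inputs of measure at least $2^{-t}$ has a small core outside of which $Z$ is unpredictable. A single certificate then serves half of the inputs in the class that contain the core.

Repeating this covers almost all YES inputs with few certificates. There are few enough that a union bound lets us discard all of their light coordinates. What remains is a narrow DNF.

\subsection{Removing a Layer}

If one projection were spent on the simulation and another on switching, each circuit layer would cost two levels of the tree. Instead we split a single projection into two steps. The first step fixes most bottom gates of the tree and provides the reference. The second fixes most of the remaining ones and switches the DNF.

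\section{Preliminaries}
\label{sec:prelims}

\subsection{Notation and Conventions}

We identify $x\in\bits^m$ with its set of ones, so $x\oplus x'$ is the set on which $x$ and $x'$ differ. A \emph{weight vector} is a nonnegative vector $a$ with $\sum_ia(i)\le1$, and $a(S)=\sum_{i\in S}a(i)$. The \emph{width} of a DNF is the largest number of literals in a term. Terms never contain a variable together with its negation.

We use the following Chernoff bound. If $J$ is a sum of independent bits with mean $\mu$ and $0<\delta\le1$, then $\Pr[|J-\mu|>\delta\mu]\le2e^{-\delta^2\mu/3}$.

\subsection{Towers of Proof Systems}

A \emph{verifier} is a uniform polynomial-time machine with quantum oracle access, together with a type from the list $\mathsf{NP}$, $\mathsf{MA}$, $\QCMA$, $\QMA$, $\QMA(2)$, $\QCIP$, $\mathsf{QIP}$, $\mathsf{MIP}$, $\mathsf{MIP}^*$, $\mathsf{QMIP}$. The type determines the set of allowed prover strategies. Provers are unbounded, so this set does not depend on the oracle. The \emph{value} of a verifier is the supremum of its acceptance probability over these strategies.

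A \emph{completion} of a promise problem is a Boolean function that is one on its YES instances and zero on its NO instances.

\begin{definition}[Towers]
\label{def:tower}
A $k$-tower is a tuple of verifiers $(V_1,\ldots,V_k)$. Given an oracle $R$, it defines promise problems $P_1,\ldots,P_k$. The verifier $V_j$ has access to $R$ and, if $j\ge2$, to a completion of $P_{j-1}$. A string is a YES instance of $P_j$ if $V_j$ has value at least $2/3$ on it for every completion. It is a NO instance if the value is at most $1/3$ for every completion.

A language is in $\TOW_k^R$ if, for some $k$-tower, all its members are YES instances of $P_k$ and all its nonmembers are NO instances. Requiring every verifier to have type $\QMA$ defines $\QMAH_k^R$.
\end{definition}

The provers may depend on the completion, and the lower levels may be promise problems. Both choices make the classes larger and our lower bound stronger.

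\subsection{Certified Gates}

\begin{definition}[Certified gates]
A \emph{gate} on $m$ bits is a pair of disjoint sets $\YES,\NO\subseteq\bits^m$. The answer $0$ is \emph{invalid} on $\YES$, the answer $1$ is invalid on $\NO$, and every other answer is \emph{valid}. The gate is \emph{$W$-certified} if every $x\in\YES$ has a weight vector $a_x$ such that
\[
  a_x(x\oplus x')>1/W\qquad\text{for all }x'\in\NO .
\]
\end{definition}

This is one-sided fractional certificate complexity~\cite{Aar08}. The next lemma is the hybrid argument of~\cite{BBBV97}, applied to proof systems as in~\cite{AIK22}.

\begin{lemma}
\label{lem:bbbv}
Let a verifier make at most $Q\ge1$ quantum queries to $x\in\bits^m$. Let $\YES$ and $\NO$ be the sets on which its value is at least $2/3$ and at most $1/3$, respectively. This gate is $100Q^2$-certified.
\end{lemma}
\begin{proof}
For $x\in\YES$, fix a strategy accepted with probability at least $0.6$, and purify the whole interaction. Let $q_j(i)$ be the probability that measuring the $j$-th query gives address $i$, and put $a_x=\frac1Q\sum_jq_j$.

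Run the same strategy on $x'$ and let $D=x\oplus x'$. Changing the queries one at a time moves the final state by at most
\[
  2\sum_j\sqrt{q_j(D)}\le2Q\sqrt{a_x(D)}
\]
in Euclidean norm. If $a_x(D)\le1/(100Q^2)$, this is at most $0.2$. Then $x'$ is accepted with probability at least $0.4$, so $x'\notin\NO$.
\end{proof}

\begin{lemma}
\label{lem:compose}
Suppose each input of a $W$-certified gate is computed from $y$ by a decision tree of depth at most $d$, where $d\ge1$. The resulting gate on $y$ is $Wd$-certified.
\end{lemma}
\begin{proof}
Let $x(y)\in\YES$ be the string of tree outputs. For each $i$, place weight $a_{x(y)}(i)/d$ on every variable that tree $i$ reads on $y$. The total weight is at most one. If $x(y')\in\NO$, the trees whose outputs change have total weight more than $1/W$. Each of them reads, on $y$, a variable in $y\oplus y'$.
\end{proof}

A \emph{circuit of depth $k$} has $k$ layers of gates and a single output gate, which forms layer $k$. Each gate reads input bits and gates of lower layers. A \emph{valid labeling} assigns each gate a bit that is a valid answer on the labels of its inputs. The circuit \emph{decides an input as $1$} if, under every valid labeling, the output gate reads a string in its $\YES$ set. It decides the input as $0$ if that string is always in its $\NO$ set.

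\part{Technical Tools}

\section{Incompressibility and Classical Simulation}
\label{sec:sim}

\subsection{References}

\begin{definition}[References]
\label{def:ref}
Let $x\in\bits^m$ and $r$ be jointly distributed, where $r$ determines a string $x^r\in\bits^m$. Put $Z=x\oplus x^r$. We call $r$ a \emph{$\gamma$-reference} for $x$ if both of the following hold.
\begin{enumerate}
\item \textbf{Incompressibility.} For every value of $r$ and every $V\subseteq[m]$,
\[
  \Pr[V\subseteq Z\mid r]\le\gamma^{|V|}.
\]
\item \textbf{Hiding.} Each value of $x$ has a family of disjoint subsets of $[m]$, called its \emph{groups}. Conditioned on $x$, the set $Z$ is a union of groups, and each group is included independently with probability at most $\gamma$.
\end{enumerate}
We call $x$ \emph{$s$-bounded} if all its groups have size at most $s$.
\end{definition}

\begin{lemma}[Light weights]
\label{lem:light}
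Let $\xi_j$ be random bits with $\E\prod_{j\in V}\xi_j\le\gamma^{|V|}$ for all $V$. Let $a$ be a weight vector whose entries are at most $\kappa$, and suppose $\gamma\le\kappa/2$. Then, for all $\theta\ge0$,
\[
  \Pr\Bigl[\sum_ja(j)\xi_j\ge\theta\Bigr]\le2\cdot2^{-\theta/\kappa}.
\]
\end{lemma}
\begin{proof}
Since $2^z\le1+z$ on $[0,1]$, expanding the product gives
\[
  \E\,2^{\sum_ja(j)\xi_j/\kappa}
  \le\E\prod_j\Bigl(1+\frac{a(j)\xi_j}{\kappa}\Bigr)
  \le\prod_j\Bigl(1+\frac{\gamma a(j)}{\kappa}\Bigr)
  \le e^{\gamma/\kappa}\le2 .
\]
Now apply Markov's inequality.
\end{proof}

\subsection{The Simulation Theorem}

\begin{theorem}[Classical simulation]
\label{thm:sim}
Let $m,W,s,t$ be positive integers, and set
\[
  w=60\,s\,t\,W^2\log_2(m+1).
\]
Fix a $W$-certified gate on $m$ bits. Let $r$ be a $\gamma$-reference for $x$, where $\gamma\le1/(2w)^2$. There are DNFs $G_r$ of width at most $w$, one for each value of $r$, such that
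\[
  \Pr[G_r(x)\text{ is invalid at }x]\le3\cdot2^{-t}+\Pr[x\text{ is not $s$-bounded}].
\]
\end{theorem}

The choice of a largest eligible set below follows~\cite{Cak26a}. It is a form of density restoration~\cite{GPW17}.

\begin{proof}
Set
\[
  k_0=4sWt,\qquad u=t+k_0\log_2(m+1),\qquad
  \kappa_1=\frac1{4Wt},\qquad\kappa_2=\frac1{10Wu}.
\]
Then $k_0\le u$, $t+4\le u$, and $12Wu\le w$. In particular, $\gamma\le\min\{\kappa_1,\kappa_2\}/2$.

\emph{A certificate has little weight on its own set $Z$.}
Fix an $s$-bounded $x\in\YES$. Call a group \emph{heavy} if its weight under $a_x$ exceeds $\kappa_1$. Let $K=K(x,r)$ be the union of the heavy groups contained in $Z$. Then $|K|\le s/\kappa_1=k_0$. By hiding and Lemma~\ref{lem:light}, applied to the remaining groups,
\[
  \Pr\bigl[a_x(Z\setminus K)\ge1/(2W)\bigm|x\bigr]\le2\cdot2^{-2t}\le2^{-t}.
\]
Call $x$ \emph{tame for $r$} if it is an $s$-bounded YES input and $a_x(Z\setminus K)<1/(2W)$. Thus
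\begin{equation}
\label{eq:tame}
  \Pr[x\in\YES\text{ is not tame for }r]\le2^{-t}+\Pr[x\text{ is not $s$-bounded}].
\end{equation}

\emph{Choosing the terms.}
Fix $r$, and let $\mu$ be the conditional distribution of $x$. Now $Z$ and $K$ are functions of $x$. Start with the empty DNF. Let $E$ be the set of tame inputs that satisfy no term chosen so far. While $\mu(E)>2^{-t}$, add a term as follows.
\begin{enumerate}
\item There are at most $(m+1)^{k_0}$ values of $K(x,r)$. Choose a value $K$ for which $E'=\{x\in E:K(x,r)=K\}$ has $\mu(E')\ge2^{-u}$.
\item For $U\subseteq[m]\setminus K$, put $E'[U]=\{x\in E':U\subseteq Z\}$. Call $U$ \emph{eligible} if
\[
  \mu(E'[U])\ge2^{-u}\gamma^{|U|/2}.
\]
The empty set is eligible. Choose a largest eligible $U$, and put $V=K\cup U$.
\item Choose any $x^*\in E'[U]$, and put $H=\{i\notin V:a_{x^*}(i)>\kappa_2\}$.
\item Add the term that says ``$V\subseteq Z$ and $H\cap Z=\varnothing$.''
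\end{enumerate}
Since $x^r$ is fixed, this term is a conjunction of literals of $x$.

\emph{Width and number of terms.}
Incompressibility gives $\mu(E'[U])\le\gamma^{|U|}$. Together with eligibility, this gives $\gamma^{|U|/2}\ge2^{-u}$. Since $\gamma\le1/4$, we obtain
\[
  |U|\le u,\qquad\mu(E'[U])\ge2^{-2u}.
\]
Also $|H|\le10Wu$. So the term has width at most $k_0+u+10Wu\le12Wu\le w$.

Every member of $E'[U]$ satisfies $V\subseteq Z$. For $i\notin V$, the set $U\cup\{i\}$ is not eligible, and therefore
\[
  \mu(E'[U\cup\{i\}])<2^{-u}\gamma^{(|U|+1)/2}\le\sqrt\gamma\,\mu(E'[U]).
\]
We have $|H|\sqrt\gamma\le10Wu/(2w)<1/2$. By a union bound over $H$, the new term is satisfied on at least half of the measure of $E'[U]$. Each iteration thus lowers $\mu(E)$ by at least $2^{-2u-1}$, and the process stops with at most $2^{2u+1}$ terms. Call the result $G_r$. By the stopping rule,
\begin{equation}
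\label{eq:uncovered}
  \mu\{x:x\text{ is tame and }G_r(x)=0\}\le2^{-t}.
\end{equation}

\emph{The terms rarely accept a NO input.}
Consider one term, with its associated $V,H,x^*$, and put $Z^*=x^*\oplus x^r$. If $x$ satisfies the term, then
\[
  x\oplus x^*=Z\oplus Z^*\subseteq(Z^*\setminus V)\cup\bigl(Z\setminus(V\cup H)\bigr).
\]
The first set on the right has weight less than $1/(2W)$ under $a_{x^*}$, because $x^*$ is tame and $K\subseteq V$. So if $x\in\NO$, the second set has weight more than $1/(2W)$.

All weights outside $V\cup H$ are at most $\kappa_2$. By incompressibility and Lemma~\ref{lem:light}, this event has $\mu$-probability at most $2\cdot2^{-5u}$. Summing over the terms,
\begin{equation}
\label{eq:false}
  \mu\{x\in\NO:G_r(x)=1\}\le2^{2u+1}\cdot2^{1-5u}\le2^{-t}.
\end{equation}
Average \eqref{eq:uncovered} and \eqref{eq:false} over $r$, and add \eqref{eq:tame}.
\end{proof}

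\section{Switching Lemmas}
\label{sec:switch}

\subsection{Projections of DNFs}

We need a version of H\aa stad's switching lemma~\cite{Has86} for projections, as in~\cite{HRST17}. We prove it by Razborov's encoding method~\cite{Raz95}.

Partition the variables into \emph{blocks}. A \emph{state} of a block assigns each of its variables a value in $\{0,1,*\}$. The state is \emph{live} if it contains a star. A \emph{projection} $\rho$ gives each block $b$ a state $\rho_b$.

A live state has two \emph{fillings}: all stars become zero, or all stars become one. For a DNF $G$, let $G|_\rho$ be the resulting function of one bit per live block. A partial assignment \emph{falsifies} a term if it sets one of the term's literals to false.

\begin{lemma}[Projection switching]
\label{lem:switch}
Let $G$ have width at most $w$, and let the states $\rho_b$ be independent. Suppose that, for every block $b$ and every term $T$ with at most $w$ literals inside $b$, there is a map $c_{b,T}$ with these properties.
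\begin{enumerate}
\item It sends each live state that does not falsify $T$ to a star-free extension of that state that satisfies $T$.
\item For every star-free $\tau$,
\[
  \sum_{\sigma:\,c_{b,T}(\sigma)=\tau}\Pr[\rho_b=\sigma]\le\eta\Pr[\rho_b=\tau].
\]
\end{enumerate}
If $8\eta w\le1$, then for every $d\ge1$, the function $G|_\rho$ has a decision tree of depth less than $d$, except with probability $2^{-d}$.
\end{lemma}
\begin{proof}
\emph{The tree.}
Order the terms, start from $\rho$, and proceed in stages. If every term is falsified, output $0$. Otherwise, let $T$ be the first term that is not falsified. Let $B$ be the set of blocks in which $T$ has a literal on a star. If $B$ is empty, output $1$. Otherwise, query all blocks in $B$, fill them according to the answers, and begin the next stage. This tree computes $G|_\rho$.

\emph{Encoding.}
Suppose the tree has a path with at least $d$ queries. Fix one, and cut it after the first stage at which the number of queries reaches $d$. Let its stages use the terms $T_1,\ldots,T_e$ and the disjoint nonempty sets $B_1,\ldots,B_e$. Put $j=\sum_i|B_i|\ge d$. Obtain $\rho'$ from $\rho$ by applying $c_{b,T_i|_b}$ to each $b\in B_i$, where $T_i|_b$ is the part of $T_i$ inside $b$.

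\emph{Decoding.}
Let $\sigma_i$ be the partial assignment at the start of stage $i$. Let $\sigma_i'$ agree with $\sigma_i$ on $B_1\cup\cdots\cup B_{i-1}$ and with $\rho'$ elsewhere. Then $\sigma_i'$ extends $\sigma_i$, so it falsifies all terms before $T_i$.

It does not falsify $T_i$. Indeed, it satisfies $T_i$ on the blocks of $B_i$. On the blocks of later stages it changes only stars, and $T_i$ has no literal on those. Hence $T_i$ is the first term that $\sigma_i'$ does not falsify.

It follows that $\rho$ can be recovered stage by stage from $\rho'$ and the following record. For each $i$, the record gives the size $|B_i|$, the choice of $B_i$ among the at most $w$ blocks that meet $T_i$, the original states of these blocks, and the tree's answers on them.

\emph{Counting.}
Fix $\rho'$ and the sizes, and sum $\Pr[\rho]/\Pr[\rho']$ over all records, starting with the last stage. Each queried block contributes a factor of at most $w$ for its identity, $\eta$ for its original state, and $2$ for its answer. There are $2^{j-1}$ sequences of sizes with sum $j$. Summing over $\rho'$, the failure probability is at most
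\[
  \sum_{j\ge d}2^{j-1}(2\eta w)^j\le(4\eta w)^d\le2^{-d}.\qedhere
\]
\end{proof}

\subsection{Restrictions of Certified Gates}

This subsection is not used in the main separation. A \emph{$p$-random restriction} leaves each variable free with probability $p$ and otherwise fixes it uniformly, independently across variables.

\begin{theorem}[Switching lemma for proof systems]
\label{thm:uniform}
Fix a $W$-certified gate on $m$ bits and an integer $t\ge1$. Put $w=60tW^2\log_2(m+1)$, and let $p\le1/(64w^3)$. There are decision trees $D_\rho$ of depth less than $t$ on the free variables such that
\[
  \Pr[D_\rho(x)\text{ is invalid at }x]\le4\cdot2^{-t},
\]
where $\rho$ is a $p$-random restriction and $x$ is a uniform extension of $\rho$.
\end{theorem}
\begin{proof}
Put $\gamma=1/(2w)^2$. Sample $x$ uniformly, and place each coordinate in a set $J$ independently with probability $2\gamma$. Let $r=x^r$ equal $x$ outside $J$ and be freshly uniform on $J$. Declare each member of $J$ free with probability $p/(2\gamma)$, and let $\rho$ fix all other coordinates as in $x$. Then $(\rho,x)$ has the required distribution.

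The set $x\oplus r$ includes each coordinate independently with probability $\gamma$. It is independent of $x$, and also independent of $r$. So $r$ is a $\gamma$-reference whose groups are singletons. Theorem~\ref{thm:sim} with $s=1$ gives DNFs $G_r$ with error at most $3\cdot2^{-t}$.

Given $r$, the coordinates of $\rho$ are independent. Each is a star with probability $p$ and takes each Boolean value with probability at least $(2\gamma-p)/2\ge\gamma/2$. Lemma~\ref{lem:switch} therefore applies with singleton blocks and $\eta=2p/\gamma\le1/(8w)$. It gives trees that depend on $(\rho,r)$ and have total error at most $4\cdot2^{-t}$.

Finally, conditioned on $\rho$, the free bits of $x$ are independent of $r$. For each $\rho$, fix the value of $r$ that minimizes the error.
\end{proof}

\part{Separating the Levels of the Hierarchy}

\section{The Distributional Separation}
\label{sec:dist}

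Fix $k\ge1$, and let $n$ be sufficiently large. We call a quantity \emph{small} if it is at most $n^{c}\,2^{-n/8}$ for a constant $c$ that depends only on $k$.

\begin{definition}[The predicate $F_{k,n}$]
\label{def:formula}
A \emph{cell} is the NOR of $n$ input bits. The function $F_{k,n}$ is a read-once tree of NOR gates of height $k$ whose leaves are disjoint cells. The root has fan-in within $2$ of $2^n\ln2$. Every other gate of the tree has fan-in within $2$ of $n2^n\ln2$. Both fan-ins are computed in time $\poly(n)$ from a rational approximation of $\ln2$.
\end{definition}

\begin{theorem}[Distributional separation]
\label{thm:main}
Let $L=\lfloor2^{n/100}\rfloor$.

\smallskip\noindent
\textbf{$\PiP_k$ upper bound.} Given $1^n$ and query access to $R$, the statement $F_{k,n}(R)=1$ is a $\PiP_k$ predicate.

\smallskip\noindent
\textbf{Lower bound for proof systems.} Let $C$ be a circuit of depth $k$ with at most $2^L$ gates, all of them $L$-certified. For uniform $R$,
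\[
  \Pr[C\text{ decides }R\text{ as }F_{k,n}(R)]\le\frac12+n^{c_k}2^{-n/8},
\]
where $c_k$ depends only on $k$.
\end{theorem}

\section{The \texorpdfstring{$\PiP_k$}{Pi-k} Upper Bound}
\label{sec:upper}

A NOR gate equals one exactly when all its children equal zero. Unfolding this $k$ times gives $k$ alternating quantifiers over $O(n)$-bit child indices, starting with a universal one. The remaining predicate evaluates one cell with $n$ queries. This proves the first part of Theorem~\ref{thm:main}.

\section{The Lower Bound for Proof Systems}
\label{sec:lower}

We remove the layers of $C$ from the bottom up. Section~\ref{sec:regular} describes the class of formulas that we maintain. Section~\ref{sec:projection} defines a projection that lowers the height of such a formula by one. Section~\ref{sec:layer} shows that the same projection turns a certified gate into a shallow decision tree. Section~\ref{sec:finish} combines these steps.

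\subsection{Regular Formulas}
\label{sec:regular}

We consider read-once NOR formulas of height $h\le k$ with at most $2^{2kn}$ leaves, all at depth $h$. The leaves are independent $\Ber(q)$ variables, for a common $q\le2^{-n/2}$. For a node $v$, write $\pi(v)=\Pr[v=1]$.

Such a formula is \emph{$\varepsilon$-regular} if
\[
  |\ln\pi(\mathrm{root})+\ln2|\le\varepsilon
  \qquad\text{and}\qquad
  |\ln\pi(v)+n\ln2|\le\varepsilon
  \quad\text{for every other gate }v .
\]
It is \emph{regular} if it is $\varepsilon$-regular for a small $\varepsilon$. In a regular formula, every gate has $\pi(v)\ge e^{-n}$, and every gate other than the root has $\pi(v)\le2^{1-n}$.

\begin{lemma}[Perturbation]
\label{lem:perturb}
Let a NOR gate $v$ have independent inputs that equal one with probabilities $p_i\le1/4$, and suppose $\pi(v)\ge e^{-n}$. If each $p_i$ is multiplied by a factor in $[e^{-\theta},e^\theta]$, where $\theta\le1/2$, then $\ln\pi(v)$ changes by at most $3n\theta$.

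Consequently, let $\theta$ be small, and perturb the probabilities of all nodes on one level of a regular formula in this way, keeping them independent. Then $\ln\pi(v)$ changes by at most $(3n)^k\theta$ at every higher node $v$.
\end{lemma}
\begin{proof}
We have $-\ln\pi(v)=\sum_i-\ln(1-p_i)$, so $\sum_ip_i\le n$. For $|z|\le1/2$, the derivative of $-\ln(1-p_ie^z)$ in $z$ is $p_ie^z/(1-p_ie^z)\le3p_i$. This proves the first claim. The second follows by applying it level by level.
\end{proof}

Regard $F_{k,n}$ as a formula whose leaves are the cells, so that $q=2^{-n}$. It has at most $2^{2kn}$ leaves. If all children of a gate had probability exactly $2^{-n}$, our fan-ins would put $\ln\pi(v)$ within $O(n2^{-n})$ of its target. Lemma~\ref{lem:perturb} and induction on the height then show that $F_{k,n}$ is regular.

\subsection{The Projection}
\label{sec:projection}

Let $F$ be a regular formula of height $h\ge2$ with leaves $x$. The \emph{block} of a bottom gate $b$ is its set of leaves. Write $\pi_b=\pi(b)$, and let $\beta(S)$ be the probability that $S$ is exactly the set of marked leaves in this block. Thus $\beta(\varnothing)=\pi_b$. Set
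\[
  \omega=2^{-n/4},\qquad q'=2^{-n/2},\qquad
  \lambda_b=\frac{(1-\omega)\,\pi_b}{\omega\,(1-\pi_b)\,q'}\le2\omega .
\]
We generate the \emph{content} of each block, that is, its set of marked leaves, independently.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\underline{Sampling block $b$}
\begin{enumerate}
\item With probability $1-\omega$, the block is \emph{closed}. Draw its content from $\beta$ conditioned on being nonempty.
\item Otherwise the block is \emph{open}. Draw $S_b$ from $\beta$.
  \begin{itemize}
  \item If $S_b=\varnothing$, the block is \emph{void} and its content is empty.
  \item If $S_b\neq\varnothing$, the block is \emph{live} with probability $\lambda_b$. Otherwise it is \emph{dead} and its content is $S_b$.
  \end{itemize}
\item If the block is live, draw a new variable $y_b$ from $\Ber(q')$. The content is empty if $y_b=1$, and it is $S_b$ if $y_b=0$.
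\end{enumerate}
\end{minipage}}
\end{center}

Let $\rho$ record the outcomes of steps 1 and 2. It defines a projection whose stars are the sets $S_b$ of the live blocks. Given $\rho$, the $y_b$ are independent $\Ber(q')$ variables, and each leaf of $F$ depends on at most one of them.

Let $F'$ be the formula of height $h-1$ obtained by replacing each live bottom gate $b$ with the leaf $y_b$ and deleting all other bottom gates.

\begin{lemma}[The formula survives]
\label{lem:survive}
\leavevmode
\begin{enumerate}
\item The sampled leaves $x$ are independent $\Ber(q)$ variables.
\item The formula $F'$ is regular, except with small probability over $\rho$.
\item The probability that $F(x)\neq F'(y)$ is small.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The distribution.}
Block $b$ is live with probability $\omega(1-\pi_b)\lambda_b=(1-\omega)\pi_b/q'$. So its content is empty with probability
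\[
  \omega\pi_b+(1-\omega)\pi_b=\pi_b .
\]
In every branch, nonempty contents $S$ occur with probability proportional to $\beta(S)$. Hence the content has distribution $\beta$.

\emph{Regularity.}
Let $v$ be a parent of bottom gates, and put $\Lambda=\sum_b\pi_b$, summed over its children. Then $-\ln\pi(v)=\Lambda(1+O(2^{-n}))$, so $1/2\le\Lambda\le n$. The number $J$ of live children of $v$ is a sum of independent bits with mean
\[
  (1-\omega)\Lambda/q'\ge2^{n/2}/4 .
\]
By the Chernoff bound, $J$ is within a factor $1\pm2^{-n/8}$ of its mean, except with probability $2\exp(-2^{n/4}/12)$. A union bound makes this hold for all $v$.

In that case, the logarithm of the probability of $v$ in $F'$ is
\[
  J\ln(1-q')=-\Lambda\bigl(1\pm O(2^{-n/8})\bigr)=\ln\pi(v)\pm O(n2^{-n/8}).
\]
Lemma~\ref{lem:perturb} handles the higher levels.

\emph{Agreement.}
The value $F'(y)$ is obtained by evaluating $F$ with every void bottom gate changed from one to zero. Over the whole experiment, the modified bottom gates are independent and equal one with probability $(1-\omega)\pi_b$.

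All bottom gates have the same depth. So the root is either increasing in all of them or decreasing in all of them. It follows that
\[
  \Pr[F(x)\ne F'(y)]=\bigl|\Pr[F(x)=1]-\Pr[F'(y)=1]\bigr|.
\]
This is small by Lemma~\ref{lem:perturb} with $\theta=2\omega$.
\end{proof}

\subsection{From a Certified Gate to a Decision Tree}
\label{sec:layer}

\begin{lemma}[The gate simplifies]
\label{lem:layer}
Fix a $3L^2$-certified gate on the leaves $x$ of $F$. There are decision trees $D_\rho$ on $y$, of depth at most $3L$, such that
\[
  \Pr_{\rho,y}[D_\rho(y)\text{ is invalid at }x]\le2^{-2L}.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the closed blocks form a reference.}
Let $r$ list the open blocks and the contents of the closed blocks. Let $x^r$ agree with $x$ on the closed blocks and be zero on the open ones. Then $Z=x\oplus x^r$ is the set of marks in open blocks. We check that $r$ is an $\omega$-reference.

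Given $r$, the sets $S_b$ of the open blocks include each leaf independently with probability $q$. Since $Z\subseteq\bigcup_bS_b$ and $q\le\omega$, incompressibility holds.

Given $x$, take the groups to be the nonempty block contents. Whether a block is open is then independent across blocks. For $S\ne\varnothing$,
\[
  \Pr[b\text{ is open}\mid b\text{ has content }S]
  =\frac{\omega\,\beta(S)(1-\lambda_bq')}{\beta(S)}\le\omega .
\]
So hiding holds too.

\emph{Step 2: simulation.}
A block with $M$ leaves has $qM\le-\ln\pi_b\le n$. Its content $S$ therefore satisfies $\E\,2^{|S|}=(1+q)^M\le e^n$. By Markov's inequality and a union bound,
\[
  \Pr[x\text{ is not $3L$-bounded}]\le2^{2kn}e^n2^{-3L}.
\]
Apply Theorem~\ref{thm:sim} with $W=3L^2$ and $s=t=3L$. The number $m$ of leaves satisfies $\log_2(m+1)\le L$, so
\[
  w\le4860\,L^7\le2^{n/12}.
\]
Hence $\omega\le1/(2w)^2$, as the theorem requires. We obtain DNFs $G_r$ of width at most $w$, with error at most $(3+2^{2kn}e^n)\,2^{-3L}$.

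\emph{Step 3: switching.}
Condition on $r$. The DNF $G_r$ is now fixed, closed blocks are constants, and the states of the open blocks are independent. In an open block, the live state with star set $S\neq\varnothing$ has probability $\lambda_b\beta(S)$. The star-free state with content $\tau$ has probability at least $(1-\lambda_b)\beta(\tau)\ge\beta(\tau)/2$. This includes $\tau=\varnothing$, which is the reason for allowing void blocks.

Let $T$ be a term with at most $w$ literals in the block, and let $N_T$ be its set of negated variables. Map the live state with star set $S$ to the star-free state with content $S\setminus N_T$. This extends the live state. If the live state does not falsify $T$, then all unnegated variables of $T$ lie in $S$, so the image satisfies $T$.

Every preimage of $\tau$ has star set $\tau\cup U$ for some $U\subseteq N_T$ disjoint from $\tau$. The preimages therefore have total probability at most
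\[
  \lambda_b\beta(\tau)\Bigl(1+\frac q{1-q}\Bigr)^{w}
  =\lambda_b\beta(\tau)(1-q)^{-w}\le2\lambda_b\beta(\tau),
\]
where we used $qw\le1/2$.

So Lemma~\ref{lem:switch} applies with $\eta=8\omega$, and $8\eta w\le1$. Except with probability $2^{-3L}$, a tree of depth less than $3L$ computes $G_r|_\rho$. Let $D_\rho$ be that tree when it exists, and a constant otherwise. The total error is at most $(4+2^{2kn}e^n)\,2^{-3L}\le2^{-2L}$.
\end{proof}

\subsection{Proof of the Lower Bound}
\label{sec:finish}

We generate $R$ in stages $j=0,\ldots,k-1$. The history up to stage $j$ determines two things:
\begin{itemize}
\item a regular formula $F_j$ of height $k-j$, whose leaves $y^{(j)}$ have their prescribed product distribution conditioned on the history;
\item a decision tree on $y^{(j)}$, of depth at most $3L$, for each input bit of $C$ and for each gate in layers $1,\ldots,j$.
\end{itemize}
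The string $R$ consists of the outputs of the trees for the input bits.

\paragraph{Stage $0$.}
Choose a uniform nonzero $n$-bit string for each cell. Let $F_0$ be $F_{k,n}$ with the cells as leaves. A cell's bits are all zero if its leaf is one, and they equal the chosen string otherwise. Each input bit is then a tree of depth at most one. Moreover, $R$ is uniform and $F_0(y^{(0)})=F_{k,n}(R)$.

\paragraph{Stage $j+1$.}
Generate $y^{(j)}$ by the projection of Section~\ref{sec:projection} for $F_j$, and put $F_{j+1}=F_j'$. By part 1 of Lemma~\ref{lem:survive}, $R$ remains uniform. Each old variable depends on at most one new variable, so the existing trees do not get deeper.

Compose each gate in layer $j+1$ with the trees of its inputs. By Lemma~\ref{lem:compose}, this gives a $3L^2$-certified gate on $y^{(j)}$, which depends only on the history up to stage $j$. Assign it the tree given by Lemma~\ref{lem:layer}.

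If $F_{j+1}$ is not regular, stop, and draw its leaves from their prescribed distribution to complete $R$.

\paragraph{Faithful runs.}
Call a run \emph{faithful} if it does not stop early, $F_{k-1}(y^{(k-1)})=F_{k,n}(R)$, and the outputs of the trees form a valid labeling of layers $1,\ldots,k-1$. Lemma~\ref{lem:survive} bounds the failure of the first two conditions by a small quantity. By Lemma~\ref{lem:layer}, the third fails with probability at most $2^L\cdot2^{-2L}$. So a run is faithful except with small probability.

\paragraph{The output gate.}
Fix a history that did not stop early, and write $y=y^{(k-1)}$. The formula $F_{k-1}$ is the NOR of independent $\Ber(q)$ variables with $q\le2^{-n/2}$. By regularity, $\Pr[y=0]$ differs from $1/2$ by a small amount. The output gate, composed with the trees of its inputs, is a $3L^2$-certified gate $(\YES,\NO)$ on $y$.

Suppose the run is faithful and $C$ decides $R$ as $F_{k,n}(R)$. Any valid labeling of the lower layers extends to the output gate. Hence
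\begin{equation}
\label{eq:correct}
  \text{either}\quad y=0\text{ and }y\in\YES,
  \qquad\text{or}\quad y\neq0\text{ and }y\in\NO .
\end{equation}
We bound the probability of \eqref{eq:correct} over $y$ in two cases.
\begin{enumerate}
\item If $0\notin\YES$, it is at most $\Pr[y\ne0]$.
\item If $0\in\YES$, let $a$ be the certificate of $0$. Every $y\in\NO$ has $a(y)>1/(3L^2)$, while $\E\,a(y)\le q$. By Markov's inequality, \eqref{eq:correct} has probability at most $\Pr[y=0]+3L^2q$.
\end{enumerate}
In both cases the bound exceeds $1/2$ by at most a small amount. Averaging over histories and adding the probability of an unfaithful run proves Theorem~\ref{thm:main}. \qed

\appendix
\part*{Appendix}

\section{From Circuits to the Random Oracle}
\label{app:oracle}

\begin{theorem}[Random oracle separation]
\label{thm:random}
With probability one over a uniform oracle $R:\bits^*\to\bits$, for every $k\ge1$, there is a unary language in $(\PiP_k)^R\setminus\TOW_k^R$.
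\end{theorem}
\begin{proof}
Fix $k$. Store the input of $F_{k,n}$ at the addresses $0^n1z$, where $z$ is the $O(n)$-bit name of an input bit. Different values of $n$ use disjoint addresses. The language
\[
  A^R=\{1^n:F_{k,n}(R)=1\}
\]
lies in $(\PiP_k)^R$ by Theorem~\ref{thm:main}.

\emph{A tower gives a circuit.}
Fix a $k$-tower and $n$. The output gate of a circuit $C_n$ represents $V_k$ on input $1^n$. Going downward, layer $j$ has one gate for each string short enough to be queried by a gate of layer $j+1$. This gate represents $V_j$ on that string. Its inputs are the bits of $R$ and the gates of layer $j-1$ that $V_j$ can query. Its $\YES$ and $\NO$ sets are defined by value at least $2/3$ and at most $1/3$.

Since $k$ is constant, all strings involved have length $\poly(n)$. So $C_n$ has $2^{\poly(n)}$ gates, and each is $\poly(n)$-certified by Lemma~\ref{lem:bbbv}.

In every valid labeling, the labels of layer $j$ are consistent with $P_j$. To see this, suppose it holds for layer $j-1$, and extend those labels to a completion of $P_{j-1}$. By Definition~\ref{def:tower}, the gate of a YES instance of $P_j$ then reads a string in its $\YES$ set, so its label is one. The same holds for NO instances.

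Therefore, if the tower witnesses $A^R\in\TOW_k^R$, then for every $n$ the following event occurs:
\[
  \mathcal E_n:\qquad C_n\text{ decides }R\text{ as }F_{k,n}(R).
\]

\emph{Each tower succeeds with probability zero.}
Fix all bits of $R$ other than the input of $F_{k,n}$. By Lemma~\ref{lem:compose}, the gates remain $\poly(n)$-certified. For large $n$, Theorem~\ref{thm:main} bounds the conditional probability of $\mathcal E_n$ by $2/3$.

The event $\mathcal E_n$ depends on finitely many bits. Choose large $n_1<n_2<\cdots$ so that the addresses of $F_{k,n_{i+1}}$ are longer than all those on which $\mathcal E_{n_1},\ldots,\mathcal E_{n_i}$ depend. Then
\[
  \Pr[\mathcal E_{n_1}\cap\cdots\cap\mathcal E_{n_i}]\le(2/3)^i ,
\]
which tends to zero. A union bound over the countably many towers and values of $k$ completes the proof.
\end{proof}

\begin{corollary}
With probability one over $R$, the following hold relative to $R$ for every $k\ge1$.
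\begin{enumerate}
\item $\QMAH_k\subsetneq\QMAH_{k+1}$ and $\TOW_k\subsetneq\TOW_{k+1}$.
\item Neither $\QMAH_k$ nor $\TOW_k$ is closed under complement.
\item $\SigP_{k+1}\not\subseteq\BQP^{\QMAH_k}$, even with access to the promise problems of level $k$.
\end{enumerate}
\end{corollary}
\begin{proof}
Deterministic verifiers show that $\SigP_k\subseteq\QMAH_k\subseteq\TOW_k$, and that $\PiP_k\subseteq\QMAH_{k+1}$. Together with Theorem~\ref{thm:random}, this gives the first two items.

The class $\BQP^{\QMAH_k}$ is closed under complement and contained in $\QMAH_{k+1}$. If it contained $\SigP_{k+1}$, we would have $\PiP_{k+1}\subseteq\QMAH_{k+1}$, contradicting Theorem~\ref{thm:random}.
\end{proof}

\end{document}
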